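\documentclass[10pt,oneside,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theoremM}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{add}[theorem]{Addendum}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\sv}{\mathfrak s}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dv}{\operatorname{div}}

\title[Flexibility of conservative partial hyperbolicity]{Flexibility of volume preserving\\ partially hyperbolic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
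We show that, when the center has large dimension, the splitting of the tangent bundle is the only obstruction to the existence of a non-singular volume preserving partially hyperbolic flow. For example, such a flow exists on every closed orientable manifold of dimension $4k+3\ge 323$. In high dimensions we also obtain $C^0$ density of partial hyperbolicity among volume preserving diffeomorphisms isotopic to the identity, provided that the tangent bundle splits. The proof inserts nilmanifold plugs into a divergence free vector field and aligns them by volume preserving Nash twists. A second construction shows that $S^n$ supports a volume preserving partially hyperbolic diffeomorphism exactly when $n=7,11,15,\dots$
\end{abstract}
\maketitle

\section{Introduction}

Which closed manifolds support volume preserving partially hyperbolic dynamics? This question lies behind the constructions of Gogolev, Ontaneda and Rodriguez Hertz~\cite{GORH,G,GRH}; see also~\cite{Wi}. We answer it when the center has large dimension, and for spheres. Manifolds, diffeomorphisms and flows are $C^\infty$ unless stated otherwise.

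As in~\cite{GRH}, a flow $\varphi^t$ on a closed manifold $M$ is called {\it partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero subbundles, a Riemannian metric and constants $\lambda<1<\mu$ such that
\begin{equation}\label{def}
\|D\varphi^tv^s\|<\lambda^t<\|D\varphi^tv^c\|<\mu^t<\|D\varphi^tv^u\|,\qquad t\ge1,
\end{equation}
for all unit vectors $v^*\in E^*$. If the generator $V$ has no zeros, then the normal bundle $TM/\R V$ splits as $E^s\oplus (E^c/\R V)\oplus E^u$. Our main result is a converse.

\begin{theoremM}
Let $s,u\ge1$ and let $M$ be a closed connected manifold with a volume form $m$ and $\dim M\ge 40(s+u)^3$. Let $V$ be a non-singular vector field whose normal bundle splits as $F^s\oplus F^c\oplus F^u$, where $F^s$ and $F^u$ have ranks $s$ and $u$. Then $V$ is homotopic, through non-singular vector fields, to the generator of an $m$-preserving partially hyperbolic flow with $\dim E^s=s$ and $\dim E^u=u$.
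\end{theoremM}

No invariance of $F^s\oplus F^c\oplus F^u$ is assumed. The surgeries of~\cite{G,GRH} start from a partially hyperbolic system with an Anosov submanifold, and the new manifold is an output of the construction. Here the manifold is prescribed and no initial hyperbolicity is needed. Dupont~\cite{D} proved that every closed orientable manifold of dimension $4k+3$ has three pointwise independent vector fields, so we obtain the following.

\begin{corollary}
A closed orientable manifold of dimension at least $320$ with three pointwise independent vector fields supports a volume preserving partially hyperbolic flow. In this range of dimensions this includes all compact Lie groups and all closed orientable manifolds of dimension $4k+3$, in particular the spheres $S^{4k+3}$.
\end{corollary}

For diffeomorphisms we use the pointwise definition, as in~\cite{GORH,ACW}. Namely, $f$ is partially hyperbolic if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into non-zero subbundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded.

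\begin{add}\label{add}
Let $s,u,M$ and $m$ be as in the Main Theorem, and assume that $TM$ has independent subbundles of ranks $s$ and $u$. Then every $m$-preserving diffeomorphism isotopic to the identity is a $C^0$ limit of $m$-preserving partially hyperbolic diffeomorphisms with $\dim E^s=s$ and $\dim E^u=u$.
\end{add}

The first simply connected examples were built in~\cite{GORH}, where the case of $S^7$ is posed as an open problem. It lies below the range of the Main Theorem, and we treat it by a different construction.

\begin{theorem}\label{spheres}
The sphere $S^n$ supports a volume preserving partially hyperbolic diffeomorphism if and only if $n=4k+3$ with $k\ge1$.
\end{theorem}

By~\cite[Theorem A]{ACW}, stable ergodicity is $C^1$ dense among $C^2$ volume preserving partially hyperbolic diffeomorphisms. Hence the examples in Addendum~\ref{add} and Theorem~\ref{spheres} have stably ergodic perturbations.

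\begin{remark}
We do not claim that the dimension bound is optimal. We do not obtain flows on low dimensional spheres, and the method says nothing about Anosov systems.
\end{remark}

Several ingredients are borrowed. Inserting plugs along a complete transversal goes back to Wilson~\cite{W}, and our model is a variant of the Borel--Smale nilmanifold~\cite{Sm}. Composing strongly hyperbolic maps with a map that puts their bundles in transverse position is the $h$-transversality of Bonatti, Gogolev, Hammerlindl and Potrie~\cite{BGHP}. Section~\ref{s3} adapts Nash's twist~\cite{N} and Gromov's use of formal solutions~\cite{Gr}. A change of strong direction, which is the theme of Section~\ref{s4}, occurs along wandering orbits in~\cite{H}.

\section{The proof of the Main Theorem}

Write $\dim M=n+1$ and $\nu=TM/\R V$. In dimension at least four every non-singular vector field is homotopic, through such fields, to a divergence free one~\cite{As}. So we assume that $V$ preserves $m$. We also take $F^s,F^c,F^u$ smooth.

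\subsection{Outline of the proof}

A plug sits on a transversal $N\times(\text{cube})$, where $N$ carries a partially hyperbolic flow. Its transition map moves each copy of $N$ by this flow. The time of motion is huge on a central part, the {\it core}, and tapers to zero near the boundary. We first place the plugs so that all orbits arrive at cores with bounded gaps.

Partial hyperbolicity then reduces to transversality. From one core to the next, the unstable space must be carried to a complement of the center-stable space, and similarly backwards in time. The difficulty is that in between the orbit may cross tapering zones, where the derivative is neither bounded nor uniformly hyperbolic. However, such orbit segments can only degenerate into concatenations of segments with fewer crossings. This allows an induction on the number of crossings. Each step deals with a compact set of bad segments, which we repair by a $C^0$ small volume preserving map. The repair uses the strong non-integrability of the center-stable and center-unstable distributions of $N$, and it is guided by the splitting of $\nu$.

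\subsection{The model}

We say that an $\R^p$-valued 1-form $\eta$ has {\it type} $[r,r']$ if at every point $\eta$ is onto and, for every non-zero linear functional $\xi$ on $\R^p$, the restriction of $d(\xi\eta)$ to $\ker\eta$ has rank between $r$ and $r'$. Pull-back by a local diffeomorphism preserves the type. Let
$$
a=s+3,\qquad b=au+u+3,\qquad d=1+3u(2a+1)+3s(2b+1).
$$
Then $4d+2=6+84(s+u)+120su+24s^2u\le40(s+u)^3$, and hence $n\ge 4d+1$.

\begin{lemma}\label{model}
There exist a closed connected parallelizable $d$-manifold $N$, a volume preserving flow $\psi^t$ on $N$, an $\R^u$-valued form $\alpha$ of type $[2a,2au]$, an $\R^s$-valued form $\beta$ of type $[2b,2bs]$, and bundle maps $U\colon N\times\R^u\to TN$, $S\colon N\times\R^s\to TN$ such that
\begin{enumerate}
\item $\alpha U=Id$, $\beta S=Id$, $\alpha S=0$, $\beta U=0$;
\item the splitting $\im S\oplus(\ker\alpha\cap\ker\beta)\oplus\im U$ is invariant, and $\dot\psi$ lies in the middle summand;
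\item $D\psi^t=e^{2t}U\alpha+O(e^t)$ and $D\psi^{-t}=e^{2t}S\beta+O(e^t)$ for $t\ge0$.
\end{enumerate}
\end{lemma}

In (3), $\alpha$ and $\beta$ are evaluated at the source point, $U$ and $S$ at the target point.

\begin{proof}
Let $\vartheta>1$ be the real root of $x^3=x+1$. It is a unit whose two complex conjugates have modulus $\vartheta^{-1/2}$, and $\Z[\vartheta]$ is a lattice in $\R\times\C$. For a commutative ring $R$ let $H_a(R)=R^a\times R^a\times R$, with product
$$(p,q,z)(p',q',z')=(p+p',q+q',z+z'+p\cdot q').$$
The $\Z[\vartheta]$-points form a cocompact lattice in $H_a(\R\times\C)^u\times H_b(\R\times\C)^s$.

Choose $\omega\in\R$ so that $\lambda_t=(e^t,e^{-t/2+i\omega t})$ equals $\vartheta$ at $t=\log\vartheta$. Let $\delta_t$ act by $(p,q,z)\mapsto(\lambda_tp,\lambda_tq,\lambda_t^2z)$ on the first $u$ factors and by the inverse map on the last $s$ factors. Then $\delta_{\log\vartheta}$ induces an automorphism of the compact quotient. Let $\psi^t\colon N\to N$ be its suspension with return time $\log\vartheta$.

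Applying $\delta_{-t}$ to a left invariant frame at height $t$, and adding $\dot\psi$, gives a global frame in which $D\psi^t=D\delta_t\oplus1$. The exponent $2$ occurs on the centers of the $u$ copies of $H_a(\R)$; these give $U$. The exponent $-2$ occurs on the centers of the $s$ copies of $H_b(\R)$; these give $S$. All other blocks are conformal with exponents in $[-1,1]$. The components of $\alpha$ and $\beta$ are the forms $e^{2t}(dz-p\cdot dq)$ and $e^{-2t}(dz-p\cdot dq)$ of the respective real factors. On $\ker\alpha$ we have $d(\xi\alpha)=-e^{2t}\sum_i\xi_i\,dp^{(i)}\wedge dq^{(i)}$, which gives the type of $\alpha$. The same computation applies to $\beta$.
\end{proof}

\subsection{Placing the tubes}

A {\it tube} is a copy of $N\times[-2,2]^{n-d}$ embedded in an open $n$-disk transverse to $V$. Its {\it core} is $N\times[-1,1]^{n-d}$ and its {\it fibers} are the sets $N\times\{z\}$. Let $Y$ be a finite disjoint union of tubes. A {\it $\delta_0$-chain} is a trajectory which follows $V$, except that on arriving at a point $y\in Y$ it may jump to any point of the same tube within distance $\delta_0$ of the fiber of $y$. Interiors of subsets of transversals are taken in the transversal and are marked by ${}^\circ$.

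\begin{lemma}\label{cover}
There exist a finite disjoint union $Y$ of tubes of arbitrarily small diameter and numbers $\delta_0,R>0$ such that every $\delta_0$-chain arrives at the union $C$ of the cores within time $R$.
\end{lemma}

\begin{proof}
Take a compact transversal $\Sigma$ and a compact smoothly triangulated set $K\subset\Sigma^\circ$ such that $K^\circ$ meets every orbit. (A finite disjoint union of disks will do~\cite{W}.) By compactness $K^\circ$ meets every orbit segment of some fixed length. Fix a thin flow box with entrance $\Sigma$, and $n+1$ parallel copies $\Sigma_n,\dots,\Sigma_0$ of $\Sigma$ inside it, crossed in this order. We identify them with $\Sigma$.

All tubes will lie in these copies, so the number of jumps per unit time is bounded independently of the tubes. Hence there is $\delta>0$ such that, if all tubes have diameter less than $\delta$, every chain enters the flow box through $K$ in bounded time. Subdivide $K$ into simplices much smaller than $\delta$, and let $K^p$ be the $p$-skeleton.

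Given a union of tubes $Y_p\subset\Sigma$ with union of cores $C_p$, and a compact set $Z\subset\Sigma$, let $Z^\sharp$ be the union of $Z\setminus Y_p^\circ$ and all fibers that meet $Z\setminus C_p^\circ$. This set is compact. Starting from $O_{-1}=\varnothing$, we construct $Y_p$ and open sets $O_p\supset K^p$ such that
\begin{equation}\label{sharp}
(\overline{O_p})^\sharp\subset O_{p-1},\qquad p=0,\dots,n.
\end{equation}
The condition $\{x\}^\sharp\subset O_{p-1}$ is open in $x$, so it suffices to arrange $(K^p)^\sharp\subset O_{p-1}$.

The open $p$-simplices have disjoint neighborhoods $\R^p\times\R^{n-p}$ of diameter less than $\delta$ which meet $K^p$ in $\R^p\times\{0\}$. After rescaling both factors, $O_{p-1}$ contains the part of $K^p$ outside the cubes $(-1,1)^p\times\{0\}$, and also the sets $([-2,2]^p\setminus(-1,1)^p)\times B$, where $B$ is the unit ball of $\R^{n-p}$. Being parallelizable, $N$ embeds in $\R^{2d+1}$ with trivial normal bundle. Since $n\ge4d+1$, at least one of the following cases occurs.

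{\it Case $p\ge2d+1$.} Embed $N\times[-2,2]^{p-d}$ in $\R^p$. Translate and dilate it so that $N\times(-1,1)^{p-d}$ contains $[-1,1]^p$. The tube is its product with $[-2,2]^{n-p}$. The part of $K^p$ in the tube and outside the open core is a union of fibers, and it lies in $O_{p-1}$.

{\it Case $n-p\ge2d+1$.} Embed $N\times[-2,2]^{n-p-d}$ in $B$ so that $N\times\{0\}$ passes through the origin. The tube is its product with $[-2,2]^p$. The fibers which meet $K^p$ outside the open core lie in $([-2,2]^p\setminus(-1,1)^p)\times B\subset O_{p-1}$.

This proves~\eqref{sharp}. Place $Y_p$ in $\Sigma_p$. If $\delta_0$ is small, a chain which arrives at $\Sigma_p$ in $O_p\setminus C_p$ leaves it in $O_{p-1}$. Since $K\subset O_n$ and $O_{-1}=\varnothing$, a chain which enters through $K$ arrives at a core.
\end{proof}

Fix $Y,C,\delta_0,R$. Identify $TY$ with $\nu|_Y$ and equip $Y$ with the volume $\iota_Vm$. By Moser's theorem~\cite{Mo} with parameters, we can reparametrize the fibers so that this volume is the product of the invariant volume of $N$ and a volume on the cube. Extend $\alpha,\beta,U,S$ to $Y$ using this product structure.

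A tube lies in a disk, so $F^s$ and $F^u$ are trivial over it. It has the homotopy type of $N$, while the manifold of $(s+u)$-frames in $\R^n$ is $d$-connected. Hence a trivializing frame of $F^s\oplus F^u$ is homotopic to $(S,U)$. After a homotopy of the splitting we therefore have
\begin{equation}\label{match}
F^s=\im S,\qquad F^c=\ker\alpha\cap\ker\beta,\qquad F^u=\im U\qquad\text{on }Y.
\end{equation}
Choose a metric on $\nu$ for which the splitting is orthogonal and $U,S$ are isometric.

Let $\rho\colon Y\to[0,1]$ be a smooth function which is constant on fibers, vanishes exactly on $C$ and equals $1$ near $\partial Y$. For $0\le\e<1$ put $\rho_\e=\e+(1-\e)\rho$ and
$$
G_\e(y,z)=\big(\psi^{-\log\rho_\e(z)}(y),z\big).
$$
The map $G_0$ is defined only off $C$. Each $G_\e$ preserves the volume and the splitting~\eqref{match}, and is the identity near $\partial Y$. Since $d\log\rho_\e=O(1/\rho_\e)$, Lemma~\ref{model} gives, uniformly in $\e$,
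\begin{equation}\label{DG}
\rho_\e^2\,DG_\e=U\alpha+O(\rho_\e),\qquad \rho_\e^2\,DG_\e^{-1}=S\beta+O(\rho_\e).
\end{equation}

\subsection{Passages}

The generators of linear flows on $\nu$ which cover the flow of $V$ form an affine space. So there is a continuous path $P_\tau$, $\tau\in[0,1]$, of such linear flows, where $P_0$ is induced by the derivative of the flow of $V$ and $P_1$ preserves $F^s\oplus F^c\oplus F^u$.

A {\it corrector} is a pair $(h,H_\tau)$ as follows.
\begin{enumerate}
\item $h\colon Y\to Y$ is a diffeomorphism which moves points by less than $\delta_0$ and is joined to the identity by a volume preserving isotopy with compact support in $Y^\circ$.
\item $H_\tau\colon TY\to TY$, $\tau\in[0,1]$, is a continuous path of bundle isomorphisms covering $h$ and equal to the identity near $\partial Y$, such that $H_0=Dh$ and $H_1$ preserves the splitting~\eqref{match}.
\end{enumerate}
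For example, the identity is a corrector.

Fix a corrector and $\e\ge0$. The {\it passage from} $x\in Y$ is the following chain. Apply $h$ and flow along $V$ to the next point $y\in Y^\circ$. If $y\in C$, stop. Otherwise call $y$ a {\it crossing} and continue with the passage from $G_\e(y)$.

By Lemma~\ref{cover} a passage lasts at most $R$. Hence the number $\ell^\e(x)$ of its crossings is bounded independently of $x$, $\e$ and the corrector. Let $L^\e_\tau(x)$ be the composition of the maps $H_\tau$, $P_\tau$ and $DG_\e$ along the passage. Thus $L_0^\e$ is the true derivative, while $L_1^\e$ preserves the splitting. Let $w^\e(x)$ be the product of the numbers $\rho_\e(y)^2$ over the crossings. By~\eqref{DG}, the maps $w^\e(L^\e_\tau)^{\pm1}$ are uniformly bounded for a fixed corrector. Define the square matrices
$$
A^\e_\tau(x)=w^\e\,\alpha L^\e_\tau U,\qquad B^\e_\tau(x)=w^\e\,\beta(L^\e_\tau)^{-1}S .
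$$
We omit the superscript when $\e=0$. The passage from $x$, with $\e=0$, is {\it transverse} if $A_\tau(x)$ and $B_\tau(x)$ are invertible for all $\tau$.

\begin{lemma}\label{limit}
Fix a corrector. Let $x_i\in C$, $\tau_i\to\tau$ and $0\le\e_i\to0$. After passing to a subsequence, there are points $x^0=\lim x_i$, $x^1,\dots,x^r$ of $C$ such that
$$r+\ell(x^0)+\dots+\ell(x^r)\le\ell^{\e_i}(x_i)$$
for all $i$, and
$$
A^{\e_i}_{\tau_i}(x_i)\to A_\tau(x^r)\cdots A_\tau(x^0),\qquad B^{\e_i}_{\tau_i}(x_i)\to B_\tau(x^0)\cdots B_\tau(x^r).
$$
If $r=0$, the durations of the passages converge to that of the passage from $x^0$.
\end{lemma}

\begin{proof}
We may assume that the number of crossings is constant. We may also assume that the endpoints, the crossings, their images under $G_{\e_i}$, and all arrival times converge. Consider a sequence of crossings $y_i\to y$.

If $y\in\partial Y$, then $G_{\e_i}$, $h$ and $H_\tau$ are the identity near $y$, so this crossing contributes nothing. If $y\in Y^\circ\setminus C$, then $G_{\e_i}\to G_0$ in $C^1$ near $y$, and $y$ is a crossing of the limit trajectory. If $y\in C$, then $G_{\e_i}(y_i)$ converges to a point $x'\in C$, and the normalized derivative converges to $U(x')\alpha(y)$ by~\eqref{DG}. The normalized inverse converges to $S(y)\beta(x')$. In this case one passage of the limit trajectory ends at $y$ and the next starts at $x'$. The points $x'$ so obtained are $x^1,\dots,x^r$.

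Finally, $Y^\circ$ is open and transverse to $V$, so every arrival of the limit trajectory at $Y^\circ$ is a limit of arrivals. All the assertions follow.
\end{proof}

\subsection{Making all passages transverse}

Let $O\subset Y^\circ$ be open. A {\it flag field} on $O$ is a pair $\sigma=(D,E)$ of continuous subbundles $E\subset D\subset TO$, where $E$ has rank $s$ and $D$ has corank $u$. It is {\it transverse} at a point if $D\cap\im U=0$ and $E\cap\ker\beta=0$ there. The next proposition is proved in Section~\ref{s3}.

\begin{prop}\label{hp}
Let $\sigma_\tau=(D_\tau,E_\tau)$, $\tau\in[0,1]$, be a path of flag fields which is constant outside a compact set $Q\subset O$. Assume that $D_0$ is the kernel of a smooth $\R^u$-valued form of type $[2a,2au]$, and that $\sigma_1$ is transverse on a compact set $Z\subset O$. Let $Q'\subset O$ be a compact neighborhood of $Q$. Then there exist
\begin{enumerate}
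\item an arbitrarily $C^0$ small volume preserving isotopy $k_t$, $k_0=id$, supported in $Q'$;
\item a path of flag fields from $k_1^*\sigma_0$ to $\sigma_1$, all transverse on $Z$,
\end{enumerate}
such that the path $k_t^*\sigma_0$ followed by the path in \textup{(2)} is homotopic to $\sigma_\tau$, relative to the endpoints and to $O\setminus Q'$.
\end{prop}

\begin{prop}\label{all}
There is a corrector for which all passages from $C$ are transverse, possibly after reparametrizing the path $P_\tau$.
\end{prop}

\begin{proof}
Assume that all passages from $C$ with fewer than $j$ crossings are transverse. For $j=0$ this is vacuous. We change the corrector so that the same holds for passages with at most $j$ crossings. Since $\ell$ is bounded independently of the corrector, this suffices.

{\it Step 1: the bad set.} Let $\Delta$ be the set of $x\in C$ with $\ell(x)=j$ whose passage is not transverse. Apply Lemma~\ref{limit} to $x_i\in\Delta$, $\e_i=0$ and parameters $\tau_i$ at which invertibility fails. If $r>0$ or $\ell(x^0)<j$, then all limit passages have fewer than $j$ crossings. The limit matrices are then invertible, a contradiction. So $r=0$ and $x^0\in\Delta$. Thus $\Delta$ is compact and the duration of the passage is continuous on $\Delta$.

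Extend the duration continuously to a neighborhood $O$ of $\Delta$ in $Y^\circ$. If $O$ is small, the passage from any $x\in O$ arrives at a unique point $e(x)\in Y^\circ$ at a time close to this duration, and it makes at least $j$ crossings before that. The point $e(x)$ need not lie in $C$. The map $e$ is a local diffeomorphism. Composing $H_\tau$, $P_\tau$ and $DG_0$ up to $e(x)$ gives continuous bundle maps $\hat L_\tau$ covering $e$, with $\hat L_0=De$.

Let $\Gamma=\{x\in O:\ell(x)=j\}$. A point $x$ lies in $\Gamma$ exactly when $e(x)\in C$ and there are at most $j$ crossings before $e(x)$. Both conditions are closed, so $\Gamma$ is closed in $O$. On $\Gamma$ we have $\hat L_\tau=L_\tau$. Put
$$
\sigma_\tau=\hat L_\tau^*(\ker\alpha,\im S).
$$
Then $\sigma_1=(\ker\alpha,\im S)$ is transverse everywhere. The passage from $x\in\Gamma$ is transverse if and only if all $\sigma_\tau$ are transverse at $x$.

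{\it Step 2: the new corrector.} Let $\chi\colon O\to[0,1]$ have compact support $Q$ and equal $1$ near $\Delta$. Let $Q'\subset O$ be a compact neighborhood of $Q$ with smooth boundary. The compact set $\Gamma\cap C\cap Q'$ has a compact neighborhood $Z$ at each point of which either $\chi=1$ or all $\sigma_\tau$ are transverse.

The path $\sigma_\tau$ is homotopic to the path $\sigma_{\tau\chi}$ followed by the path $\sigma_{\chi+\tau(1-\chi)}$. To make this homotopy stationary off $Q$, we replace $\tau$ by $\max(0,2\tau-1)$ in $P_\tau$ and $H_\tau$, which does not affect transversality of passages. The second of the two paths is transverse on $Z$. To the first we apply Proposition~\ref{hp}; note that $D_0=\ker e^*\alpha$. Then we slide the initial point of the resulting path along $k_t^*\sigma_0$. After reparametrizing $k_t$, this gives a continuous family $\sigma_{\tau,t}$, $(\tau,t)\in[0,1]^2$, such that
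$$
\sigma_{\tau,0}=\sigma_\tau,\qquad\sigma_{0,t}=k_t^*\sigma_0,\qquad\sigma_{1,t}=\sigma_1,\qquad \sigma_{\tau,t}=\sigma_\tau\ \text{ off }Q',
$$
and all $\sigma_{\tau,1}$ are transverse on $Z$.

We lift this family to bundle isomorphisms $K_{\tau,t}$ which cover $k_t$, equal the identity off $Q'$, and satisfy $K_{\tau,t}^*\sigma_\tau=\sigma_{\tau,t}$. On three sides of the square take $K_{\tau,0}=Id$, $K_{0,t}=Dk_t$, and let $K_{1,t}$ be parallel transport along the isotopy for a connection which preserves~\eqref{match}. The linear group acts transitively on flags, so the homotopy lifting property extends $K$ to the square. Put
$$
h'=h\circ k_1,\qquad H'_\tau=H_\tau\circ K_{\tau,1}.
$$
This is a corrector if $k_1$ is sufficiently $C^0$ small.

{\it Step 3: verification.} The sets $Q'$ and $Z$ were chosen before $k_1$. By compactness, for a sufficiently small $k_1$ the following hold:
\begin{enumerate}
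\item[(a)] every new passage from a point of $Q'$ has at least $j$ crossings;
\item[(b)] if $x\in C\cap Q'$ and $k_1(x)\in\Gamma$, then $x\in Z$.
\end{enumerate}
Consider a new passage from $x\in C$ with at most $j$ crossings. If $G_0(y)\in Q'$ for one of its crossings $y$, then by (a) it would have at least $j+1$ crossings. So the modification acts only at the starting point. If $x\notin Q'$, this is an old passage with $x\notin\Delta$, and hence it is transverse. If $x\in Q'$, it has exactly $j$ crossings and consists of $k_1$ followed by the old passage from $k_1(x)$. Then $k_1(x)\in\Gamma$, and $x\in Z$ by (b). The flag pulled back along the new passage is $\sigma_{\tau,1}(x)$, which is transverse for all $\tau$.
\end{proof}

\subsection{Proof of partial hyperbolicity}

Write $\sv_1\ge\sv_2\ge\dots$ for singular values. We use the criterion of Bochi and Gourmelon~\cite{BG}. If $\sv_{i+1}/\sv_i$ decays uniformly exponentially along a linear cocycle over a compact base, then there is a dominated splitting whose dominating bundle has rank $i$. The conorm on this bundle and the norm on the other one are then comparable to $\sv_i$ and $\sv_{i+1}$.

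Fix the corrector of Proposition~\ref{all}. From now on $\tau=0$ and $\e>0$. In a thin flow box $Y\times[0,t_1]$ we have $V=\partial_t$ and $m=dt\wedge\iota_Vm$. In the first half of the box add to $V$ the field $-\kappa(t)\log\rho_\e\cdot\dot\psi$, where $\kappa\ge0$ is a bump function of integral $1$. In the second half add the generator of a compactly supported volume preserving isotopy from the identity to $h$, stationary near its ends. The resulting field $V_\e$ preserves $m$ and is homotopic to $V$. Its transition map through the box is $h\circ G_\e$.

Let $\Theta=1-\kappa(t)\log\rho_\e$ in the box and $\Theta=1$ elsewhere. The field $X=V_\e/\Theta$ preserves $\Theta m$. Denote by $\Pi^t$ the linear flow which it induces on its normal bundle.

By Lemma~\ref{limit} and Proposition~\ref{all}, there is $c\in(0,1)$ such that for all small $\e$ and all $x\in C$
$$
\|w^\e(L_0^\e)^{\pm1}\|,\quad\|(A^\e_0)^{-1}\|,\quad\|(B_0^\e)^{-1}\|\ \le\ 1/c .
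$$
By~\eqref{DG}, the derivative from one arrival at $C$ to the next is
$$
L_0^\e\circ DG_\e=\frac1{\e^2w^\e}\big(w^\e L^\e_0U\alpha+O(\e)\big).
$$
Suppose that $\|v\|\le4c^{-2}\|\alpha v\|$, and let $v'$ be the image of $v$ under the map in parentheses. For small $\e$ we have $\|\alpha v'\|\ge\frac c2\|\alpha v\|$ and $\|v'\|\le\frac2c\|\alpha v\|$. Hence the cone $\{\|v\|\le4c^{-2}\|\alpha v\|\}$, which contains $\im U$, is invariant.

Consider an orbit segment which consists of $j$ successive returns to $C$. Let $\Lambda$ be the sum of $-\log\rho_\e$ over all its trips through the box, and let $t$ be its duration for $X$. Then
$$
\Lambda\ge j\log(1/\e),\qquad\Lambda\le t\le\Lambda+Rj.
$$
The cone estimate gives $\sv_u(\Pi^t)\ge(c/2)^je^{2\Lambda}$. Since $U\alpha$ has rank $u$, formula~\eqref{DG} gives $\|\bigwedge^{u+1}DG_\e\|=O(\rho_\e^{-2u-1})$. The other factors of $\Pi^t$ are bounded, and there are $O(j)$ of them. Therefore $\|\bigwedge^{u+1}\Pi^t\|\le c_1^je^{(2u+1)\Lambda}$, and
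$$
\sv_{u+1}(\Pi^t)\le\big\|\textstyle\bigwedge^{u+1}\Pi^t\big\|\big/\sv_u(\Pi^t)^u\le c_2^je^{\Lambda},
$$
where $c_1,c_2$ do not depend on $\e$. We can make $j/\Lambda$ as small as we wish by fixing a small $\e$. An arbitrary orbit segment differs from one of the above by two segments of bounded duration. Hence there is $c_3$ such that
$$
\sv_u(\Pi^t)\ge c_3^{-1}e^{1.8t},\qquad\sv_{u+1}(\Pi^t)\le c_3e^{1.2t},\qquad t\ge0.
$$
The same argument with $S,\beta,B^\e_0$ gives the same bounds for $\sv_s(\Pi^{-t})$ and $\sv_{s+1}(\Pi^{-t})$.

We obtain dominated splittings $\nu^{cs}\oplus\nu^u$ and $\nu^s\oplus\nu^{cu}$ of the normal bundle. Vectors outside $\nu^{cu}$ grow in the past, so $\nu^u\subset\nu^{cu}$. Likewise $\nu^s\subset\nu^{cs}$. Thus the normal bundle is $\nu^s\oplus\nu^c\oplus\nu^u$, where $\nu^c=\nu^{cs}\cap\nu^{cu}$. The uniform exponential rates of the summands lie in $(-\infty,-1.8]$, $[-1.2,1.2]$ and $[1.8,\infty)$.

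Let $E^c\subset TM$ be the preimage of $\nu^c$. The line $\R X$ has rate zero, so the usual geometric series gives invariant lifts $E^s,E^u$ of $\nu^s,\nu^u$, and the three bundles obey the same bounds. If $T$ is large, the flow of $TX$ satisfies~\eqref{def} with $\mu=\lambda^{-1}=e^{1.5T}$. Finally, by Moser's theorem, a diffeomorphism isotopic to the identity carries $\Theta m$ to a constant multiple of $m$. Conjugating by it proves the Main Theorem. \qed

\subsection{Proof of Addendum~\ref{add}}

Let $f_0$ preserve $m$ and be isotopic to the identity. Let $V$ be the suspension field on its mapping torus. This field is divergence free. The mapping torus is a trivial bundle over the circle, so the normal bundle of $V$ splits as required. Carry out the construction with $\Sigma=K$ equal to a fiber. The tubes then lie in fibers, and the return map $f$ of $V_\e$ to $\Sigma$ preserves $m$. It is partially hyperbolic because $Df$ is given by $\Pi^t$ at the return times. Moreover, $f$ is the composition of $f_0$ with $\dim M+1$ maps which move points only within tubes. The tubes are arbitrarily small, so $f$ is arbitrarily $C^0$ close to $f_0$. \qed

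\section{Volume preserving transversality via Nash twists}\label{s3}

In this section we prove Proposition~\ref{hp}. We will deform an $\R^p$-valued 1-form $\eta$ on $O$ while almost preserving an $\R^q$-valued 1-form $\zeta$. There are two cases:
\begin{enumerate}
\item[(I)] $p=u$, $\eta$ has type $[2a,2au]$, and $q=0$;
\item[(II)] $p=s$, $\eta$ has type $[2b,2bs]$, $q=u$, and $\zeta$ has type $[2a,2au]$.
\end{enumerate}
Write $\omega=(\eta,\zeta)$. In both cases, for any subspace $P\subset\ker\omega_x$ of codimension at most two,
\begin{equation}\label{onto}
d\omega\colon\textstyle\bigwedge^2P\to\R^{p+q}\quad\text{is onto.}
\end{equation}
Indeed, otherwise $d(\xi\eta)=d(\xi'\zeta)$ on $P$ for some $(\xi,\xi')\ne0$. Restriction to a hyperplane lowers the rank of a 2-form by at most two. In case (I) the left side has rank at least $2a-4>0$, while the right side is zero. In case (II), if $\xi\ne0$, the left side has rank at least $2b-2(u+2)>2au$, which exceeds the rank of the right side. If $\xi=0$, the right side has rank at least $2a-2(s+2)>0$. Each possibility is contradictory.

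The sign $\approx$ means that the uniform error can be made as small as we wish.

\subsection{Divergence free fields}

The divergence of a bivector field is defined additively by
$$\partial(P\wedge Q)=[P,Q]+(\dv P)Q-(\dv Q)P.$$
A direct computation shows that $\partial(P\wedge Q)$ is divergence free and that
\begin{equation}\label{leibniz}
\partial(fP\wedge Q)=f\,\partial(P\wedge Q)+(Pf)Q-(Qf)P.
\end{equation}

In the next two lemmas $\theta$ is a function on an open set $\Omega\subset O$ on which $(\omega,d\theta)$ is onto $\R^{p+q+1}$, and $\K=\ker\omega\cap\ker d\theta$. All vector fields and isotopies in their statements have compact support in $\Omega$.

\begin{lemma}\label{fields}
Let $c\colon\Omega\to\R^{p+q}$ be smooth with compact support.
\begin{enumerate}
\item There is a divergence free field $Z$ with $d\theta(Z)=0$ and $\omega(Z)=c$.
\item There are finitely many divergence free sections $P_l,Q_l$ of $\K$ such that $\sum_ld\omega(P_l,Q_l)\approx c$.
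\end{enumerate}
\end{lemma}

\begin{proof}
For a section $\pi$ of $\bigwedge^2\K$ we have $d\theta(\partial\pi)=0$ and $\omega(\partial\pi)=-d\omega(\pi)$. So (1) follows from~\eqref{onto}.

For (2), by a partition of unity we may assume that there are a function $\phi$ and a section $T$ of $\K$ with $d\phi(T)=1$. Let $\K'=\K\cap\ker d\phi$. By~\eqref{onto}, $c$ is a finite sum of terms $d\omega(P,Q)$, where $P,Q$ are compactly supported sections of $\K'$. Again by~\eqref{onto}, we can subtract from $T\wedge P$ a compactly supported section of $\bigwedge^2\K'$ to get a bivector field $\pi_P$ with $d\omega(\pi_P)=0$. By~\eqref{leibniz},
\begin{align*}
P'&:=\partial\big(\mu^{-1}\sin(\mu\phi)\,\pi_P\big)=\cos(\mu\phi)P+O(1/\mu),\\
P''&:=\partial\big(-\mu^{-1}\cos(\mu\phi)\,\pi_P\big)=\sin(\mu\phi)P+O(1/\mu).
\end{align*}
These are divergence free sections of $\K$. Define $Q',Q''$ in the same way. Then $d\omega(P',Q')+d\omega(P'',Q'')=d\omega(P,Q)+O(1/\mu)$. Take $\mu$ large.
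\end{proof}

\subsection{The twist}

\begin{lemma}\label{twist}
Let $c\colon\Omega\to\R^p$ be continuous with compact support. There is an arbitrarily $C^0$ small volume preserving isotopy $g_t$, $g_0=id$, such that, uniformly in $t\in[0,1]$,
$$
g_t^*\eta\approx\eta+t^2c\,d\theta,\qquad(g_t^{-1})^*\zeta\approx\zeta.
$$
\end{lemma}

\begin{proof}
Take $P_l,Q_l$, $l=1,2,\dots$, from Lemma~\ref{fields} with $\sum d\omega(P_l,Q_l)\approx(2c,0)$. Let
$$
W(r)=\sum_ll^{-1/2}\big(\cos(lr)P_l+\sin(lr)Q_l\big),\qquad(\kappa_\eta,\kappa_\zeta)=\tfrac12d\omega(W,W'),
$$
where the prime is the derivative in $r$. The pair $(\kappa_\eta,\kappa_\zeta)$ is a trigonometric polynomial in $r$ with mean
$$(\bar\kappa_\eta,\bar\kappa_\zeta)=\tfrac12\sum d\omega(P_l,Q_l)\approx(c,0).$$
Applying Lemma~\ref{fields}(1) to its coefficients, we find a periodic family $Z(r)$ of divergence free fields with
$$
d\theta(Z)=0,\qquad\eta(Z')=\bar\kappa_\eta-\kappa_\eta,\qquad\zeta(Z')=\kappa_\zeta-\bar\kappa_\zeta .
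$$
Let $\Phi_{t,r}$ be the time-one map of $\Xi=t\e W(r)+t^2\e^2Z(r)$, and put
$$
g_t(x)=\Phi_{t,\theta(x)/\e^2}(x).
$$
Each $\Phi_{t,r}$ preserves $\theta$ and the volume, hence also the induced volume on each level of $\theta$. So $g_t$ is a volume preserving diffeomorphism. It is $O(\e)$-close to the identity, and its inverse is obtained by replacing $\Xi$ with $-\Xi$.

By variation of constants, $\partial_r\Phi_{t,r}=\big(\Xi'-\frac12[\Xi,\Xi']+O(\e^3)\big)\circ\Phi_{t,r}$. We have $\omega(W)=\omega(W')=0$, and therefore $\omega([W,W'])=-d\omega(W,W')$. Hence
\begin{align*}
\eta(\partial_r\Phi_{t,r})&=t^2\e^2(\eta(Z')+\kappa_\eta)+O(\e^3)=t^2\e^2\bar\kappa_\eta+O(\e^3),\\
\zeta(\partial_r\Phi^{-1}_{t,r})&=t^2\e^2(-\zeta(Z')+\kappa_\zeta)+O(\e^3)=t^2\e^2\bar\kappa_\zeta+O(\e^3).
\end{align*}
Each $\Phi_{t,r}$ is $O(\e)$-close to the identity in $C^1$. So the chain rule gives
$$
g_t^*\eta=\eta+t^2\bar\kappa_\eta\,d\theta+O(\e),\qquad(g_t^{-1})^*\zeta=\zeta+t^2\bar\kappa_\zeta\,d\theta+O(\e).\qedhere
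$$
\end{proof}

\begin{lemma}\label{path}
Let $\gamma_t$, $t\in[0,1]$, be a continuous path of continuous $\R^p$-valued 1-forms with $\gamma_0=\eta$, constant outside a compact set $Q$. Assume that $(\gamma_t,\zeta)$ is onto everywhere. Then there is an arbitrarily $C^0$ small volume preserving isotopy $g_t$, $g_0=id$, supported in any given neighborhood of $Q$, such that $g_t^*\eta\approx\gamma_t$ and $(g_t^{-1})^*\zeta\approx\zeta$ uniformly in $t$.
\end{lemma}

\begin{proof}
Near any $(x,t)$ there are coordinates $\theta_1,\dots,\theta_n$ such that each $(\gamma_t,\zeta,d\theta_i)$ is onto. By compactness, divide $[0,1]$ into finitely many intervals, and for each interval fix a finite cover of $Q$ by such charts, valid on the whole interval, together with a partition of unity. We may take the charts so that the surjectivity persists when $\gamma_t$ is replaced by any sufficiently close form.

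Now subdivide the intervals much more finely. Using the fixed partitions of unity, write each increment $\gamma_{t'}-\gamma_t$ as a finite sum of terms $c\,d\theta_i$, with $c$ compactly supported in a chart. All partial sums of an increment are uniformly small.

We add these terms one at a time. Suppose that $g$ has been constructed and that $g^*\eta$ is close to $\eta$ plus the terms already treated. The form $g^*\eta$ has the same type as $\eta$, and $(g^*\eta,\zeta,d\theta_i)$ is onto in the next chart. Apply Lemma~\ref{twist} to $g^*\eta$, $\zeta$ and the next term. Call the result $g'_t$, and continue the isotopy by $g\circ g'_t$. We have
$$
(g\circ g_t')^*\eta=(g_t')^*(g^*\eta),\qquad\big((g\circ g'_t)^{-1}\big)^*\zeta=(g^{-1})^*\big((g_t')^{-1}\big)^*\zeta .
$$
Because $g'_t$ is chosen after $g$, the new errors in both forms and the new displacement can be made arbitrarily small. There are finitely many terms, so the lemma follows.
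\end{proof}

\subsection{Proof of Proposition~\ref{hp}}

All homotopies below are supported in compact subsets of the interior of $Q'$. We are free to move the endpoint $\sigma_1$ through flag fields which are transverse on $Z$.

{\it Step 1: the unstable condition.} Write $D_\tau=\ker\gamma_\tau$, where $\gamma_\tau$ is a path of surjective forms which starts at the given smooth form and is constant away from $Q$. Lemma~\ref{path}, case (I), gives an isotopy $g_t$ with $g_t^*D_0\approx D_t$. These two paths of subbundles are joined by a short homotopy. Lift it to flags, using the prescribed lifts $g_t^*\sigma_0$ and $\sigma_t$ on two sides of the square and the constant lift $\sigma_0$ at $t=0$. The fourth side is a path from $g_1^*\sigma_0$ to $\sigma_1$ whose first component stays close to $D_1$.

It suffices to prove the proposition for this last path, and then to follow $g_t$ by $g_1\circ k_t$. So we may assume that $D_\tau\cap\im U=0$ on $Z$ for all $\tau$. Write $D_0=\ker\zeta$, where $\zeta$ is smooth of type $[2a,2au]$.

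{\it Step 2: making $D_\tau$ constant.} Let $O_1\supset Z$ be the open set where $D_\tau\cap\im U=0$ for all $\tau$. Let $\chi$ be a cut-off function with compact support in $O_1$ which equals $1$ near $Z$. The path $\sigma_\tau$ is homotopic to $\sigma_{\tau\chi}$ followed by a path which is constant near $Z$. So we may assume that $\sigma_\tau$ is constant outside a compact subset of $O_1$.

On $O_1$ each $D_\tau$ is the graph of a bundle map $D_0\to\im U$. Scale these maps to zero, and move $E_\tau$ by projection along $\im U$. Since $\im U\subset\ker\beta$, the endpoint remains transverse on $Z$. Thus we may assume that $\sigma_\tau=(D_0,E_\tau)$.

{\it Step 3: the stable condition.} Choose a path $R_t$ of automorphisms of $TO_1$ with $R_0=Id$ and $R_tE_{1-t}=E_1$. We take them to preserve $D_0$, to be the identity on $\im U$, and to be the identity outside a compact set. Let $\gamma_t=\beta\circ R_t$. This form is onto and vanishes on $\im U$, while $\zeta$ is an isomorphism on $\im U$. Hence $(\gamma_t,\zeta)$ is onto. Also $\gamma_t$ is injective on $E_{1-t}$ near $Z$.

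Apply Lemma~\ref{path}, case (II), with $\eta=\beta$, and let $k_t=g_t^{-1}$. Then $k_t^*\zeta\approx\zeta$ and $(k_t^{-1})^*\beta\approx\gamma_t$. By the first relation, $k_t^*D_0\cap\im U=0$ on $Z$. By the second, evaluated at $k_t(x)$ for $x\in Z$, the form $\beta$ is injective on $k_t^*E_{1-t}$ at $x$. Therefore $k_t^*\sigma_{1-t}$ is a path from $\sigma_1$ to $k_1^*\sigma_0$ which is transverse on $Z$. The family $k_t^*\sigma_\tau$ over the triangle $t+\tau\le1$ is the required homotopy. \qed

\section{The spheres}\label{s4}

Here we prove Theorem~\ref{spheres}. The notation is independent of the previous sections, except for the operator $\partial$ and the singular values $\sv_i$.

If $n$ is even, $TS^n$ has no proper non-zero subbundle. If $n\equiv1\pmod 4$, it has no subbundle of rank between $2$ and $n-2$; see~\cite[\S27]{St} for both facts. In either case it cannot be a sum of three non-zero bundles. The sphere $S^3$ is excluded by Burago and Ivanov~\cite{BI}. So let $n=4k+3$, $k\ge1$.

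\subsection{A flow with competing unstable directions}

Let $N$ be the Brieskorn homology sphere $\Sigma(2,5,7)$. It is a compact quotient of $\widetilde{SL}(2,\R)$ by~\cite{Mi}, and it bounds a smooth contractible 4-manifold $W$ by~\cite{AK}. Let $X,U,S$ be the standard divergence free frame on $N$, with $[X,U]=-U$ and $[X,S]=S$. Let $\alpha,\beta$ be the members of the dual coframe which correspond to $U,S$. The flow $\psi^t$ of $X$ is a volume preserving Anosov flow. It is not a suspension because $H^1(N)=0$. By the Anosov--Plante alternative~\cite{P}, the flows of $U$ and $S$ are minimal.

Let $W_+=W\cup(N\times[0,\infty))$, with a volume form which is a product on the collar. Let $a\colon W_+\to[0,\infty)$ be a smooth proper function which vanishes on $W$, depends only on the collar coordinate, and has positive derivative off $W$. Let $a_0,\dots,a_k$ be its copies on the factors of $W_+^{k+1}$, and put
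$$
M=\{a_0+\dots+a_k=1\}\subset W_+^{k+1}.
$$
This regular level bounds a compact contractible manifold homeomorphic to $W^{k+1}$. It is homeomorphic to $(N\times W^k)\cup(W\times\partial(W^k))$, which is simply connected by van Kampen's theorem. By the $h$-cobordism theorem $M$ is diffeomorphic to $S^{4k+3}$.

Give $M$ the volume induced by the product volume and the function $\sum a_i$. On $\{a_i>0\}$ we have the coordinate $x_i\in N$, the forms $\alpha_i,\beta_i$ and the divergence free fields $X_i,U_i,S_i$. These fields annihilate every $a_j$. The field $\sum a_iX_i$ is smooth on $M$ and generates a volume preserving flow $\Phi^t$. It expands $U_i$ at rate $a_i$. Put
$$
I(x)=\{i:a_i(x)=\max_ja_j(x)\},\qquad M_{ij}=\{x:i,j\in I(x)\}\quad(i\ne j).
$$
On the compact {\it walls} $M_{ij}$ the flow has no single strongest direction. We repair this by making the competing directions feed each other positively.

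\subsection{Crossing the walls}

\begin{lemma}\label{wall}
There is a divergence free field $Y$ on $M$ such that at every point of every wall $M_{ij}$
\begin{align*}
Y(a_j-a_i)\ge0&\ \Longrightarrow\ U_i(\alpha_j(Y))>0,\\
Y(a_j-a_i)\le0&\ \Longrightarrow\ S_i(\beta_j(Y))<0.
\end{align*}
\end{lemma}

\begin{proof}
{\it Step 1: a drift across the walls.} Let $g\colon N\to N$ be the time-one map of $U$. It has no periodic points. Let $E_{ij}=\{x\in M_{ij}:x_j=g(x_i)\}$. For each $x$ the directed graph $\{(i,j):x\in E_{ij}\}$ has no cycles. The positive $a_i$ can be given arbitrary derivatives with sum zero. Hence some vector at $x$ decreases $a_j-a_i$ for all edges $(i,j)$ of this graph. A partition of unity yields a field $q$ with $q(a_j-a_i)<0$ on $E_{ij}$ for all $i\ne j$.

The field $X_j$ is nowhere tangent to the submanifold $\{x_j=g(x_i)\}$. So near $E_{ij}$ there is a function $F_{ij}$ with $F_{ij}=0$ and $X_jF_{ij}=1$ on $E_{ij}$. Let $\chi_{ij}\ge0$ equal $1$ on $E_{ij}$ and be supported where $X_jF_{ij}>0$. Consider the divergence free field
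$$
Y^0=\sum_{i\ne j}\partial\big(\chi_{ij}\,\mu^{-1}\arctan(\mu F_{ij})\,X_j\wedge q\big).
$$
By~\eqref{leibniz}, for every $l$,
$$
Y^0(a_l)=\Big(\sum_{i\ne j}\frac{\chi_{ij}\,X_jF_{ij}}{1+\mu^2F_{ij}^2}\Big)q(a_l)+O(1/\mu).
$$
The factor in parentheses is at least $1$ on each $E_{ij}$. Fix $\mu$ so large that $Y^0(a_j-a_i)<0$ on $E_{ij}$. By compactness, the graph of $g$ has an open neighborhood $\Omega\subset N\times N$ such that
\begin{equation}\label{drift}
Y^0(a_j-a_i)<0\quad\text{whenever }x\in M_{ij}\text{ and }(x_i,x_j)\in\Omega.
\end{equation}

{\it Step 2: the coupling.} Let $U^{(1)},S^{(1)}$ act on the first factor of $N\times N$, and let $u^t$ be the flow of $U^{(1)}$. Take a smooth $\phi\ge0$ supported in $\Omega$ and positive on the graph of $g$. By minimality and compactness, $\int_0^L\phi\circ u^t\,dt>0$ everywhere for large $L$. The function $r=\int_0^L(L-t)\,\phi\circ u^t\,dt$ satisfies
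$$U^{(1)}r=\int_0^L\phi\circ u^t\,dt-L\phi,$$
which is positive off $\Omega$. In the same way we find $r'$ such that $S^{(1)}r'(x,y)<0$ whenever $(y,x)\notin\Omega$.

Now regard $x$ as a parameter, and let $X,U,S,\partial$ act on $y$. For large $L'$ put
$$
f=-\int_0^{L'}e^{-t}r(x,\psi^ty)\,dt,\qquad f'=\int_0^{L'}e^{-t}r'(x,\psi^{-t}y)\,dt,
$$
and $Z=\partial(fX\wedge U+f'X\wedge S)$. This field is divergence free and tangent to the second factor. By~\eqref{leibniz},
\begin{align*}
\alpha(Z)&=Xf-f=r-e^{-L'}r(x,\psi^{L'}y),\\
\beta(Z)&=Xf'+f'=r'-e^{-L'}r'(x,\psi^{-L'}y).
\end{align*}
The $x$-derivatives of the error terms tend to zero as $L'\to\infty$. So $\alpha(Z)$ and $\beta(Z)$ satisfy the same inequalities as $r$ and $r'$.

Let $Z_{ij}$ be the copy of $Z$ in the variables $(x_i,x_j)$, multiplied by a function of $a_0,\dots,a_k$ which equals $1$ on $M_{ij}$ and is supported in $\{a_i>0,\ a_j>0\}$. Put $Y=\sum_{i\ne j}Z_{ij}+\delta Y^0$ with a small $\delta>0$. Then $Y(a_l)=\delta Y^0(a_l)$. Among the coupling fields only $Z_{ij}$ contributes to $U_i(\alpha_j(Y))$ and $S_i(\beta_j(Y))$. By~\eqref{drift}, the first hypothesis in the lemma forces $(x_i,x_j)\notin\Omega$, and the second forces $(x_j,x_i)\notin\Omega$. Both conclusions follow when $\delta$ is small.
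\end{proof}

\begin{lemma}\label{positive}
Let $h$ be the time-$\e$ map of $Y$. If $\e>0$ is small, then for all $x\in M$ and $i\in I(x)$
$$
\alpha_j(Dh\,U_i)>0\ \text{ for }j\in I(hx),\qquad\beta_j(Dh^{-1}S_i)>0\ \text{ for }j\in I(h^{-1}x).
$$
\end{lemma}

\begin{proof}
For $i=j$ both numbers are close to $1$. Suppose that the first inequality fails for fixed $i\ne j$ at points $x^l\to x$, with $\e_l\to0$. Then $x\in M_{ij}$. The function $a_j-a_i$ is non-positive at $x^l$ and non-negative at $h(x^l)$, so $Y(a_j-a_i)(x)\ge0$. Since $\alpha_j(U_i)=0$ and $d\alpha_j(\cdot,U_i)=0$, Cartan's formula gives
$$
\alpha_j(Dh\,U_i)=\e\,U_i(\alpha_j(Y))+O(\e^2).
$$
By Lemma~\ref{wall} this is positive at $x^l$ for large $l$, a contradiction. The second inequality follows in the same way with $-Y$ in place of $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{spheres}}

We show that the volume preserving diffeomorphism $f=h\circ\Phi^T$ is partially hyperbolic for large $T$. Use a metric induced by a product metric for which $X,U,S$ are orthonormal on the collars. Let $\bar a=\max a_i\ge1/(k+1)$ and $I_\delta(x)=\{i:a_i(x)\ge\bar a(x)-\delta\}$. By Lemma~\ref{positive} and compactness, there are $c>0$ and $0<\delta<1/(k+1)$ such that $\alpha_j(Dh\,U_i)\ge c$ for $i\in I_\delta(x)$ and $j\in I_\delta(hx)$. The sets $I_\delta$ are constant along the orbits of $\Phi^t$, and
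$$
D\Phi^Tv=\sum_{i\in I_\delta(x)}e^{Ta_i}\alpha_i(v)U_i+O\big(Te^{T(\bar a-\delta)}\big)\|v\|.
$$

Consider the convex cones
$$\CC_\kappa(x)=\{v:\alpha_i(v)\ge\kappa\|v\|\text{ for all }i\in I_\delta(x)\}.$$
Fix $\kappa<\min\big(c/(3\|Dh\|),\,1/(2k+2)\big)$. The cone $\CC_{2\kappa}(x)$ then contains the sum of the $U_i$, $i\in I_\delta(x)$. For $v\in\CC_\kappa(x)$ the error term above is uniformly negligible compared with the sum as $T\to\infty$, and the sum has positive coefficients. Hence, for large $T$, the map $Df$ sends $\CC_\kappa(x)$ into $\CC_{2\kappa}(fx)$ and at least doubles the length of its vectors.

These cones are not continuous in $x$, but only their uniformity matters. If $v\in\CC_{2\kappa}(x)$ and $w\in T_xM$ are unit vectors, then $v\pm\frac\kappa2w\in\CC_\kappa(x)$. It follows that $\|Df^lv\|$ is comparable to $\|Df^l\|$, and that $\CC_{2\kappa}$ has uniformly bounded Hilbert diameter in $\CC_\kappa$. By Birkhoff's contraction theorem~\cite{B}, the angle between $Df^lv$ and $Df^l(v+\frac\kappa2w)$ decays uniformly exponentially. Hence so does $\sv_2(Df^l)/\sv_1(Df^l)$. By~\cite{BG} there is a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ one-dimensional, and $E^u$ is uniformly expanded.

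The map $f^{-1}$ is conjugate to $h^{-1}\circ\Phi^{-T}$, to which the same argument applies with $S_i,\beta_i$. It gives a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ one-dimensional and uniformly contracted. Then $E^s\oplus(E^{cs}\cap E^{cu})\oplus E^u$ is a partially hyperbolic splitting for $f$. \qed

\end{document}
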